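# The Noether inequality for Gorenstein stable varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an irreducible Gorenstein stable variety of odd dimension $n\ge 3$, not necessarily normal. We prove the sharp inequality $K_X^n\ge\frac{n+1}{n}p_g(X)-\frac{n^2+1}{n}$. In even dimension the optimal coefficient of $p_g(X)$ is $1$.

## Introduction

A minimal surface of general type satisfies Noether's inequality $K^2\ge 2p_g-4$. The moduli spaces of varieties of general type are compactified by stable varieties, which may be non-normal and may have log canonical singularities. On this larger class the inequality changes. Liu and Rollenske [LR] found Gorenstein stable surfaces with $K^2$ close to $p_g$. This leads to

**Question 1.** *What is the Noether inequality for Gorenstein stable varieties of dimension $n$?*

For 3-folds with canonical singularities the inequality is $K^3\ge\frac43p_g-\frac{10}3$. Kobayashi [Kob] found examples on this line. M. Chen [Ch] proved the inequality for smooth minimal 3-folds outside one class of canonical pencils. It was then proved for all smooth minimal 3-folds in [CCZ], for Gorenstein ones in [CC], and in general in [CCJ] and [CHJ].

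In higher dimension, M. Chen and Z. Jiang [CJ] showed that some linear inequality holds for varieties of general type. J. A. Chen and Lai [CL] extended Kobayashi's construction to $n$-folds of volume
$$\frac{n+1}{n}\,p_g-\frac{n^2+1}{n}.\tag{0.1}$$
We show that the answer to Question 1 depends on the parity of $n$.

**Corollary 2.** *Let $n\ge3$. The largest $a$ for which an inequality $K_X^n\ge a\,p_g(X)-b$ holds on all irreducible Gorenstein stable $n$-folds is $1+\frac1n$ if $n$ is odd, and $1$ if $n$ is even.*

In odd dimension we also determine the constant term, with no assumption on $p_g$ or on the canonical map.

**Theorem 3.** *Let $X$ be an irreducible Gorenstein stable variety of odd dimension $n\ge3$. Then*
$$K_X^n\ge\frac{n+1}{n}\,p_g(X)-\frac{n^2+1}{n}.$$
*Equality occurs for infinitely many values of $p_g(X)$.*

The proof applies adjunction to a divisor lying over the canonical base locus, as is done for 3-folds in [Ch, Theorem 4.3]. For a stable variety this can fail, because the base locus may lie in the conductor or in another log canonical centre. The main point is that parity excludes this when $n$ is odd.

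**Remark 4.** Irreducibility is used in the proof of Theorem 3. We do not settle Question 1 for reducible varieties of odd dimension.

In even dimension the base locus can lie in the conductor, and the optimal coefficient is determined for reducible varieties as well.

**Theorem 5.** (1) *Every Gorenstein stable $n$-fold satisfies $K_X^n\ge p_g(X)-n$.*

(2) *For every even $n\ge4$ there are irreducible Gorenstein stable $n$-folds with $p_g(X)$ arbitrarily large and $K_X^n\le p_g(X)+2n+1$.*

## 1. Preliminaries

### 1.1 Conventions

We work over $\mathbb C$. A *stable variety* is a connected projective scheme of pure dimension with semi-log-canonical singularities and ample canonical divisor. It is *Gorenstein* if it is Cohen–Macaulay and $\omega_X$ is invertible. We put $p_g(X)=h^0(X,\omega_X)$.

We write $L$ for $K_X$ and for all its pull-backs. Degrees on $X$, and on varieties mapping to $X$, are taken with respect to $L$.

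### 1.2 Results used

(A) *Khovanskii–Teissier inequalities* [La, §1.6]. If $A,B$ are nef divisors on a projective $m$-fold, the sequence $A^{m-i}B^i$ is log-concave.

(B) *Sectional genus* [Hö]. If $A$ is a nef and big divisor on a smooth projective $m$-fold $G$, then $(K_G+(m-1)A)A^{m-1}$ is an even integer $\ge-2$.

(C) *Clifford's theorem* [EKS]. If $A$ is a line bundle on an integral projective curve with $h^0(A)>0$ and $h^1(A)>0$, then $h^0(A)\le\frac12\deg A+1$.

(D) *The different* [Kol, §4.1]. Let $S$ be a prime divisor on a normal variety $Y$, and let $B\ge0$ be a divisor not containing $S$. If $K_Y+S+B$ is Cartier, its restriction to the normalization $S^\nu$ is $K_{S^\nu}+\operatorname{Diff}(B)$, with $\operatorname{Diff}(B)\ge0$.

### 1.3 Set-up for canonical systems

Let $X$ be an irreducible Gorenstein stable $n$-fold and put $v=L^n$. Let $Y$ be its normalization and $D\subset Y$ the conductor. Then $(Y,D)$ is log canonical and $K_Y+D\sim L$. The normalization of $D$ has degree two over its image in $X$, and we denote the corresponding involution by $\tau$.

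Let $V\subset H^0(X,L)$ be a subspace of dimension $h\ge2$. Choose a log resolution $\pi:Y'\to Y$ on which $L=M+Z$, where the movable part $M$ of $V$ is free and $Z$ is the fixed part. We blow up further when needed. Write
$$K_{Y'}\sim L+\sum_E(a_E-1)E.\tag{1.1}$$
The log discrepancies $a_E$ are non-negative integers. They equal $0$ on the components of $D$, and $1$ on all other non-exceptional divisors.

Let $\phi:Y'\to W\subset\mathbb P^{h-1}$ be the morphism onto the image, with general fibre $\Phi$. Put
$$k=\dim W,\qquad d=\deg W,\qquad e=L^{n-k}\cdot\Phi .$$
The numbers $L^{n-i}M^i$ do not increase with $i$, so
$$v\ge ed,\qquad d\ge h-k.\tag{1.2}$$
The sections of $V$ are defined on $X$. Hence $\phi\circ\tau=\phi$ on every component of $D$ not contained in the base locus.

Suppose $e=1$ and $k<n$. Then $\Phi$ is irreducible and $L^{n-k-1}\cdot Z\cdot\Phi=1$. So exactly one component $G$ of $Z$ has positive degree on $\Phi$. That degree is $1$, and $G$ has coefficient $1$ in $Z$. We call $G$ the *distinguished divisor* of $V$.

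## 2. Three lemmas

The first lemma is a form of Reid's results on surfaces of small degree [R].

**Lemma 2.1.** *Let $W\subset\mathbb P^{h-1}$ be irreducible and non-degenerate, of dimension $k$ and degree $d$. Put $N=h-k+1$, and assume $N\ge7$ and $3d<4N-9$. Then there is a rational map from $W$ to a smooth curve whose general fibre is dense in a linear space $\mathbb P^{k-1}$.*

*Proof.* This is clear for $k=1$. Otherwise take a general surface section of $W$. Let $S$ be the minimal resolution of its normalization, with hyperplane class $H$.

Since $d<2(N-1)$, Clifford's theorem shows that a hyperplane section has genus at most $d-N+1$. Thus $K_SH\le d-2N<0$. In particular $K_S^2\le9$, and
$$(K_S+H)^2\le 9+3d-4N<0.$$
So $K_S+H$ is negative on an extremal ray. Now $H$ is positive on $(-1)$-curves and $d\ge6$. Hence $S$ is a $\mathbb P^1$-bundle whose fibres are lines. The surface section is neither a plane nor a quadric, so exactly one line passes through its general point.

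Let $w\in W$ be general. We have shown that a general linear space of codimension $k-2$ through $w$ contains exactly one line of $W$ through $w$. Therefore $W$ contains a unique $\mathbb P^{k-1}$ through $w$. These spaces are the fibres of the required map. $\square$

The next lemma is Fujita's ladder argument in degree one (cf. [Fu]).

**Lemma 2.2.** *Let $L$ be ample on an integral projective $m$-fold $F$, with $L^m=1$. Let $s_1,\dots,s_k\in H^0(F,L)$ be linearly independent, where $k\le m$. Then their common zero set is irreducible of codimension $k$. At its generic point $F$ is regular, and the $s_i$ form a regular system of parameters.*

*Proof.* The divisor of $s_1$ has degree one, so it is a prime divisor $F_1$ with multiplicity one. A non-zero section vanishing on $F_1$ has the same divisor on the normalization of $F$, so it is a multiple of $s_1$. Hence $s_2,\dots,s_k$ stay independent on $F_1$.

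By induction the zero set is irreducible of codimension $k$, and the intersection multiplicity is one. The local ring at its generic point is unmixed of multiplicity one, hence regular [N, Theorem 40.6]. The ideal $(s_1,\dots,s_k)$ then has colength one. $\square$

**Lemma 2.3.** *In the setting of 1.3, assume $e=1$, $k<n$ and $a_G\ge k$. Put $x=L^{n-k}M^{k-1}G$. Then*
$$v\ge d+x,\qquad nx\ge d-2.$$

*Proof.* Put $j=n-k$. The first inequality follows from
$$v\ge L^{j+1}M^{k-1}=d+L^jM^{k-1}Z.$$

Let $Y_1'$ be the intersection of $k-1$ general members of the movable part. It is smooth and irreducible of dimension $j+1$. So is $G_1=G\cap Y_1'$, of dimension $j$. By (1.1),
$$K_{Y_1'}+\Gamma\sim kL,\qquad \Gamma=\Big(\sum(1-a_E)E+(k-1)Z\Big)\Big|_{Y_1'}.$$
The coefficient of $G_1$ in $\Gamma$ is $k-a_G\le0$. Let $Y_1$ be the normalization of the image of $Y_1'$ in $X$. Applying (D) $k-1$ times shows that the push-forward of $\Gamma$ to $Y_1$ is effective.

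Cut by $j-1$ general members of $|mL|$, with $m\gg0$. This gives a birational morphism $S\to\bar S$ from a smooth surface to a normal one, and a smooth curve $C=G_1\cap S$. The divisor $M$ is positive on every component of $C$.

Successively contract the $(-1)$-curves on which both $L$ and $M$ are trivial. Let $S_0$ be the resulting surface, and let $C_0$ and $B$ be the images of $C$ and $(Z+\Gamma)|_S$. Then
$$B\equiv\lambda L-K_{S_0}-M,\qquad\lambda=k+1+(j-1)m.$$
By construction $K_{S_0}+M$ is nef over $\bar S$, so the negativity lemma gives $B\ge0$.

The coefficient of $C_0$ in $B$ is $k+1-a_G$, which is therefore $1$ or $0$. In the second case $G_1$ has negative coefficient in $\Gamma$, so $C_0$ is exceptional over $\bar S$ and $C_0^2<0$. In both cases $(B-C_0)C_0\ge0$. Hence
$$\deg K_C\le(K_{S_0}+C_0)C_0\le(\lambda L-M)C_0=m^{j-1}(\lambda x-d).$$
By adjunction on $G_1$ this reads
$$(K_{G_1}+(j-1)L)L^{j-1}\le nx-d.$$

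If $x>0$, the left side is at least $-2$ by (B). If $x=0$, it equals $m^{1-j}\deg K_C$. The curve $C$ has degree $m^{j-1}$ over the curve $\phi(Y_1')$, so it has at most $m^{j-1}$ components. Thus the left side is again at least $-2$. $\square$

## 3. Proof of Theorem 3

Throughout this section $n\ge3$ is odd and $V=H^0(X,K_X)$. We keep the notation of 1.3. Suppose that the inequality of Theorem 3 fails, that is,
$$n(v+n-h)\le h-2.\tag{3.1}$$
Since $v\ge1$, we have $h\ge n+1$. Then $n(h-n)\ge h-1$, so
$$v<2(h-n).\tag{3.2}$$
By (1.2) this forces $e=1$. We distinguish three cases.

**The first case** is $k=n$.

**Proposition 3.1.** *If $k=n$ and $e=1$, then $v\ge2(h-n)$.*

*Proof.* Let $C\subset Y'$ be cut out by $n-1$ general members of the movable part. It maps birationally onto a curve section $\Gamma$ of $W$. By (1.1),
$$K_C\sim\Big(nM+Z+\sum(a_E-1)E\Big)\Big|_C.$$
An exceptional divisor not contained in $Z$ does not meet $C$. Since all $a_E\ge0$, we get $2g(C)-2+t\ge nd$. Here $t$ counts the points of $C$ on components of $D$ not contained in $Z$.

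These $t$ points are paired by $\tau$, and $\phi$ identifies each pair. Hence $2p_a(\Gamma)-2\ge nd$. So $\mathcal O_\Gamma(1)$ is special, and (C) gives $h-n+1\le\frac d2+1$. $\square$

**The second case** is $k=n-1$ and $v=d$.

**Proposition 3.2.** *If $k=n-1$, $e=1$ and $v=d$, then $v\ge2(h-n)$.*

*Proof.* For $d\le2$ this follows from $d\ge h-n+1$. Assume $d\ge3$.

Let $C\subset X$ be the zero scheme of $n-1$ general sections. It contains the images $C_1,\dots,C_d$ of the fibres over the points $w_1,\dots,w_d$ of a general linear section of $W$. Cutting by one section at a time shows that the degrees of the irreducible components of $C$ add up to at most $v$. So there are no other components. Thus $C$ is a reduced Gorenstein curve with $\omega_C=L^{\otimes n}|_C$.

Take $s\in V$ vanishing at no $w_i$. It has a single simple zero on each $C_i$, at a base point of $V$. The base locus is therefore finite, and $G$ maps to one point $p$. Hence all $C_i$ pass through $p$, are smooth there, and are disjoint elsewhere.

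Let $\theta$ be a local generator of $L$ at $p$. The generator $\theta^n$ of $\omega_C$ has a pole on $C_i$ of order
$$\ell=n+2-2p_a(C_i).$$
This number is odd. It is independent of $i$ because the fibres are general.

If $\ell=1$, the conductor of $\mathcal O_{C,p}$ is its maximal ideal. Since $C$ is Gorenstein, its $\delta$-invariant at $p$ is then $1$, which contradicts $d\ge3$.

So $\ell\ge3$. For $u,u'\in V$, the local section $(u/\theta)(u'/\theta)(s/\theta)^{\ell-3}\theta^n$ of $\omega_C$ has at most simple poles. Its residues add up to zero:
$$\sum_{i=1}^dc_i\,\frac us(w_i)\,\frac{u'}s(w_i)=0,$$
where the $c_i\ne0$ do not depend on $u,u'$. Thus the image of $V$ in $\mathbb C^d$ is isotropic for a non-degenerate form. This image has dimension $h-n+1$, so $d\ge2(h-n+1)$. $\square$

Both propositions contradict (3.2).

**The last case** is $k\le n-1$ and $(v-d)+(n-k)\ge2$. Put $N=h-k+1$ and $\delta=d-N+1\ge0$. Since $v+n-h=(v-d)+(n-k)+\delta$, inequality (3.1) gives
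$$3\delta\le n\delta\le h-2-2n\le N-7.\tag{3.3}$$
So Lemma 2.1 applies. We get a morphism $f:Y'\to T$ to a smooth curve. Its general fibre $F$ is irreducible and is mapped by $\phi$ onto a linear $\mathbb P^{k-1}$.

Let $\mathcal E\subset f_*\mathcal O(M)$ be the subsheaf generated by $V$. It has rank $k$, and $\phi$ factors as
$$Y'\xrightarrow{\ \psi\ }\mathbb P(\mathcal E)\longrightarrow W.$$
The second map is birational, so $\deg\mathcal E=d$.

Since $d\ge h-n+1$, a contradiction with (3.1) will follow once we prove
$$nv\ge(n+1)d-2.\tag{3.4}$$
We first use the Harder–Narasimhan method of Xiao [X], in the higher-dimensional form that goes back to Ohno [O].

**Proposition 3.3.** *If $L^{n-1}F\ge2$, then $nv\ge(n+1)d$.*

*Proof.* Let $\mu_1\ge\dots\ge\mu_k\ge0$ be the Harder–Narasimhan slopes of $\mathcal E$, counted with multiplicity. Their sum is $d$.

Let $\mathcal E_i$ be the smallest piece of the filtration of rank at least $i$. After blowing up, the image of $f^*\mathcal E_i\to\mathcal O(L)$ is a line bundle $\mathcal O(M_i)$. Then $M_i-\mu_iF$ is nef and $M_1\le\dots\le M_k\le L$.

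Take distinct indices $i_0,\dots,i_r$. Replacing the factors of $L^n$ one at a time by $(M_{i_s}-\mu_{i_s}F)+\mu_{i_s}F$ gives
$$v\ge\sum_{s=0}^r\mu_{i_s}\,\big(L^{n-1-s}M_{i_0}\cdots M_{i_{s-1}}F\big).\tag{3.5}$$
In particular $v\ge2\mu_1$.

On $F$, the system $M_i$ is given by at least $i$ independent linear forms on $\mathbb P^{k-1}$. For distinct indices $i\ge2$ we can choose one form from each of these spaces, so that the chosen forms are independent and vanish at a general point. Hence the intersection number in (3.5) is at least $1$ whenever $i_0,\dots,i_{s-1}\ge2$.

Fix $m$ with $2\le m\le k$, and use the order
$$m,\ m-1,\ \dots,\ 2,\ m+1,\ \dots,\ k,\ 1.$$
We claim that the coefficient of $\mu_{m-s}$ is at least $2$ for $s<m/2$. For $s=0$ this is the hypothesis. Otherwise put $r=m-s>s$ and $c_i=L^{n-1-i}M_{r+1}^iF$. The coefficient is at least $c_s$. Since $c_0\ge2$ and $c_r\ge1$, (A) gives $c_s>1$, and the claim follows. Therefore
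$$v\ge d+\sum_{m/2<i\le m}\mu_i.$$

The set $\{2,\dots,k\}$ is covered by $\ell=\lceil\log_2k\rceil$ such intervals. So
$$\ell(v-d)\ge d-\mu_1\ge d-\tfrac v2,$$
that is, $(2\ell+1)v\ge(2\ell+2)d$. Finally $2\ell+1\le n$, because $k\le n-1$ and $n\ge3$ is odd. $\square$

**Proposition 3.4.** *If $L^{n-1}F=1$, then $a_G=k$.*

*Proof.* Let $\bar F$ be the image of $F$ in $X$. Lemma 2.2 applies to $\bar F$ and to every subspace of the $k$-dimensional space $V|_{\bar F}$.

For a prime divisor $E$ on $Y'$ put $\rho(E)=L^{n-2}EF$. Consider those $E$ with $\rho(E)>0$ which are either $\pi$-exceptional or components of $D$. Call such an $E$ *good* if it is a component of $D$ and $f\circ\tau=f$ on it. Call it *bad* otherwise. If $E$ is exceptional and $\rho(E)>0$, a dimension count gives
$$\pi(E)=\pi(E\cap F).\tag{3.6}$$

Step 1 (the good divisors). The involution $\tau$ preserves the union of their traces on $F$. So these traces map two-to-one onto their images in $\bar F$. Hence the sum of $\rho(E)$ over the good divisors is even, and $\bar F$ is not normal along their images.

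Step 2 (the bad divisors). We show that the sum of $\rho(E)$ over the bad divisors is at most $1$.

A bad divisor not contained in $Z$ cannot dominate $W$. For an exceptional divisor this follows from (3.6). For a component of $D$ it follows from $\phi\circ\tau=\phi$, since $f$ factors rationally through $W$. If $k=1$, the only possible bad divisor is therefore $G$, and we are done.

Let $k\ge2$. By Lemma 2.2 the base locus on $\bar F$ has codimension $k$. The same lemma shows that every fibre of $\bar F\dashrightarrow\mathbb P^{k-1}$ is irreducible of codimension $k-1$, with $\bar F$ regular at its generic point. Hence $\psi$ maps the bad divisors onto distinct horizontal divisors of $\mathbb P(\mathcal E)$. Moreover $\rho(E)$ is at most the relative degree of $\psi(E)$ over $T$.

Let $R$ be the reduced union of these images, and suppose that its relative degree $r$ is at least $2$. Cut $\mathbb P(\mathcal E)$ by $k-2$ general sections of $V$. This gives a ruled surface $S$ with $M^2=d$. The horizontal part $B$ of $R\cap S$ is reduced of degree $r$ over $T$. By Hurwitz's formula,
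$$0\le(K_{S/T}+B)B=(r-1)(2\,M\cdot B-rd).$$
So a general curve section $\tilde\Gamma$ of $\mathbb P(\mathcal E)$ meets $R$ in at least $d$ points.

By (3.6), the images of the exceptional bad divisors are contracted in $W$, so they miss $\tilde\Gamma$. Each of the intersection points is thus $\psi(y)$ for a general point $y$ of a bad component of $D$. Then $\psi(\tau y)$ is a different point of $\tilde\Gamma$ with the same image in $W$. Hence the image curve $\Gamma\subset\mathbb P^{N-1}$ has $p_a(\Gamma)\ge d/2$.

On the other hand $d<2(N-1)$ by (3.3). So (C) and Riemann–Roch give $p_a(\Gamma)\le\delta$. This is impossible, since $d=N-1+\delta>2\delta$. Therefore $r\le1$.

Step 3 (parity). Restricting (1.1) to $F$ gives
$$(K_F+(n-2)L)L^{n-2}=n-1+\sum_E(a_E-1)\rho(E).$$
The left side is even, and so is $n-1$. Suppose that there is a bad divisor $E$. By Steps 1 and 2 it is unique, $\rho(E)=1$, and $a_E$ is odd. Hence $E$ is not a component of $D$. It is exceptional, and log canonicity gives $a_E\ge1$.

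By Step 2, the image of $E\cap F$ in $\bar F$ is the divisor of a section in $V|_{\bar F}$. Let $V'\subset V$ consist of the sections vanishing on $\pi(E)$. By (3.6), $\dim V'=h-k+1=N$, and $V'|_F$ has dimension one. So $V'$ maps $X$ onto a curve of degree $d'\ge N-1\ge6$.

The general fibre of this map has degree one, since otherwise $v\ge2(h-k)$, against (3.2). The distinguished divisor of $V'$ is $E$, and $L^{n-1}E=0$. Lemma 2.3 applied to $V'$ now gives $d'\le2$, a contradiction. So there is no bad divisor.

Step 4 (the log discrepancy of $G$). Let $\eta$ be the generic point of the base locus of $V$ on $\bar F$. By Lemma 2.2, $\bar F$ is regular of dimension $k$ at $\eta$, and $V$ generates the maximal ideal there. Thus $G|_F$ is the divisor of the valuation $\operatorname{ord}_\eta$.

By Step 1, the image of a good divisor cannot contain $\eta$. So, over a neighbourhood of $\eta$, the divisor $\sum(a_E-1)E|_F$ is exceptional over $\bar F$. By (1.1) it is the relative canonical divisor there. Hence $a_G-1=k-1$. $\square$

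Propositions 3.3 and 3.4, together with Lemma 2.3, give (3.4). This proves the inequality of Theorem 3. Its sharpness is shown in Example 4.2.

## 4. Even dimension and sharpness

**Proposition 4.1.** *Every Gorenstein stable $n$-fold $X$ satisfies $K_X^n\ge p_g(X)-n$.*

*Proof.* Since $X$ is connected and Cohen–Macaulay, it is connected in codimension one. Order its components $X_1,X_2,\dots$ so that each $X_i$ with $i\ge2$ meets the earlier ones in a divisor.

Let $V_i$ be the restriction to $X_i$ of the sections of $K_X$ that vanish on the earlier components. Put $h_i=\dim V_i$ and $v_i=L^n\cdot X_i$. Then $p_g(X)=\sum h_i$, and $h_1\le v_1+n$ as in (1.2).

We claim that $h_i\le v_i$ for $i\ge2$. We may assume $h_i\ge2$. Let $M$ be the movable part of $V_i$ on a resolution, and let $k$ be the dimension of its image. The system $V_i$ has a fixed divisor on $X_i$, so $L^n>L^{n-1}M$. By (A),
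$$v_i=L^n>L^{n-1}M>\dots>L^{n-k}M^k\ge h_i-k.$$
This proves the claim. Summing over $i$ gives the result. $\square$

The examples use weighted hypersurface fibrations, of the same kind as those in [Kob] and [CL]. Fix an odd integer $b\ge3$ and integers $c_1,\dots,c_{n-1}\ge0$ with sum $c$. Consider the $\mathbb P(1^{n-1},2,b)$-bundle over $\mathbb P^1$ whose Cox coordinates have the following classes:
$$t_0,t_1:\ F,\qquad x_i:\ H-c_iF,\qquad y:\ 2H,\qquad z:\ bH.$$
Let $Y$ be the hypersurface
$$z^2=y^b+\sum_{i=1}^{n-1}g_i(t_0,t_1)\,x_i^{2b},$$
where $g_i\neq0$ has degree $2bc_i$ and $\prod g_i$ has only simple zeros.

Then $Y$ misses the singular locus of the bundle, and it is smooth by the Jacobian criterion. The class $H+sF$ is ample for $s>0$. The equations $x_1=\dots=x_{n-1}=y=0$ have no solution on $Y$. So on $Y$ we have
$$H^{n-1}F=1,\qquad H^n=c,\qquad K_Y=(b-n-1)H+(c-2)F.$$

**Example 4.2.** Let $n$ be odd, $b=n+2$ and $c\ge3$. Then $K_Y=H+(c-2)F$ is ample, and $K_Y^n=(n+1)c-2n$. The sections linear in the $x_i$ give $p_g(Y)\ge nc-n+1$. By Theorem 3 this is an equality, and $K_Y^n$ equals (0.1).

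**Example 4.3.** Let $n\ge4$ be even and $b=n+1$. Take $c_1=a\ge0$, $c_2=4$ and all other $c_i=0$. Choose $g_2$ to be a polynomial in $t_0^2$ and $t_1^2$.

The divisor $D=\{x_1=0\}$ is smooth. The substitution $t_0\mapsto-t_0$ defines an involution $\tau$ of $D$, whose fixed locus consists of the fibres over $t_0=0$ and $t_1=0$. Let $X$ be obtained from $Y$ by pinching along $D\to D/\tau$ (see [Fe, Théorème 5.4]).

Its singularities are normal crossings and products of a pinch point with a smooth factor. So $X$ is irreducible, Gorenstein and semi-log-canonical. The pull-back of $K_X$ is $K_Y+D=H+2F$, which is ample, so $X$ is stable. Sections of $K_Y+D$ vanishing on $D$ descend to $X$. Hence
$$K_X^n=a+4+2n,\qquad p_g(X)\ge h^0(Y,K_Y)=a+3.$$

Proposition 4.1 and Example 4.3 prove Theorem 5. Theorems 3 and 5 give Corollary 2.
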